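\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title[Global controllability for water waves]{Global controllability for water waves: large data, arbitrary bottom and arbitrary control region}
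\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider periodic irrotational gravity-capillary water waves in any dimension, over any continuous bottom lying below the rest level. We prove that any two sufficiently regular states, of arbitrary size, can be joined exactly, in any prescribed time, by a pressure supported in any given non-empty open set. Earlier results required small data, a flat or generic bottom and, for fluids of dimension three or more, the geometric control condition. The proof is nonlinear. Two opposite pressure impulses leave a quadratic effect on the whole free surface, and a Runge property of the Dirichlet--Neumann operator turns this effect into approximate controllability. Exact controllability is then obtained near a wrinkled surface, all of whose geodesics cross the control region.
\end{abstract}

\maketitle
\tableofcontents

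\section{Introduction}\label{sec:intro}

Which waves can be produced by blowing on a part of the surface of a liquid? For the full nonlinear equations the first answer is due to Alazard, Baldi and Han-Kwan \cite{ABH}: small two-dimensional gravity-capillary waves over a flat bottom are exactly controllable in any time. Zhu \cite{Zhu} proved the same in all dimensions when the control region satisfies the geometric control condition, that is, when it meets every straight line of the torus. He also showed that this condition is necessary for the three-dimensional system linearized at rest, in infinite depth. We refer to \cite{WY} for hydroelastic waves, and to \cite{Ala,DZ} for stabilization.

The closest work to ours is that of Haus and Pasquali \cite{HP}. Their Theorem 1 gives exact controllability of small two-dimensional waves for an open and dense set of bottoms in a ball of $H^{s+1/2}(\T)$. The bottom is taken generic in order to make the low eigenvalues of the linearized system simple, as their Ingham inequalities require. To our knowledge, all the available exact controllability results for the nonlinear system concern small data.

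In this paper we remove the genericity and the regularity of the bottom, the restriction on the dimension, the geometric control condition, and the smallness of the data. The proof has two parts.

The first part is approximate controllability. Apply an impulse $F/\eps$, wait for a time $\eps^2$, and apply the opposite impulse. As $\eps\to0$ the surface does not move, but outside the control region the potential gains a positive multiple of $(G(\eta)F)^2$, where $G(\eta)$ is the Dirichlet--Neumann operator. Since $G(\eta)$ is nonlocal, this gain approximates any positive function. The sign restriction is overcome by a pump, which uses the Stokes drift of short waves inside the control region to drive a current outside it. Extracting new directions from a quadratic term is the idea of Agrachev and Sarychev \cite{AS}; pairs of opposite impulses are used for Schr\"odinger equations in \cite{DN,CXZ}. The passage from nonlocal unique continuation to Runge approximation is modelled on \cite{GSU}.

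The second part is exact controllability near one well chosen trajectory, in the spirit of Coron's return method \cite{Cor}. Short waves follow the geodesics of the free surface, and we construct a surface on which the given region satisfies the geometric control condition. Near it, high frequencies are observable. For the remaining finite-dimensional obstruction we use no spectral information. We choose a trajectory for which its dimension is minimal, and show that it is then trivial. In finite dimension, the existence of trajectories with controllable linearization is studied in \cite{Son,Cor}. As in \cite{HP}, the nonlinear problem is solved with the Nash--Moser--H\"ormander theorem of Baldi and Haus \cite{BH}.

\medskip
\emph{Structure of the paper.} Sec.~\ref{subsec:model} describes the model and Sec.~\ref{sec:main} states the results. Sec.~\ref{sec:DNO} concerns the Dirichlet--Neumann operator. In Sec.~\ref{sec:symm} we symmetrize the linearized system and solve the Cauchy problem near approximate solutions. Approximate controllability is proved in Sec.~\ref{sec:approx}, and the wrinkled surface is built in Sec.~\ref{sec:geom}. Observability and local controllability near that surface occupy Secs.~\ref{sec:obs} and \ref{sec:control}. Sec.~\ref{sec:proof} concludes the proofs. The appendices state what we use from paradifferential calculus and from \cite{BH}.

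\subsection{The model}\label{subsec:model}

Fix $d\ge1$ and $g,\kappa,h>0$, and let $\T^d=(\R/2\pi\mathbb{Z})^d$. The bottom is the graph of $b:=-h+\beta$, where
\begin{equation}\label{eq:bottom}
\beta\in C(\T^d),\qquad -h+\beta<0\quad\text{on }\T^d .
\end{equation}
The fluid occupies $D_\eta=\{(x,y)\in\T^d\times\R: b(x)<y<\eta(x)\}$, so that $d=1$ and $d=2$ are the physical cases. On the free surface $\Sigma=\{y=\eta\}$ we write $\partial_N=\partial_y-\nabla\eta\cdot\nabla$, where $\nabla=\nabla_x$. Given $\psi$, let $\varphi\in H^1(D_\eta)$ minimize the Dirichlet integral among the functions equal to $\psi$ on $\Sigma$. Then $\varphi$ is harmonic and satisfies the Neumann condition at the bottom in the variational sense, as in \cite{ABZ}. We set $G(\eta)\psi=\partial_N\varphi$, and
\begin{gather*}
\rho=\sqrt{1+|\nabla\eta|^2},\qquad B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{\rho^2},\qquad V=\nabla\psi-B\nabla\eta,\\
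Q(\eta,\psi)=\tfrac12\rho^2B^2-\tfrac12|\nabla\psi|^2 .
\end{gather*}
The water waves system with external pressure $P$ is
\begin{equation}\label{eq:WW}
\begin{cases}
\eta_t=G(\eta)\psi,\\
\psi_t=Q(\eta,\psi)-g\eta+\kappa\Div(\nabla\eta/\rho)+P .
\end{cases}
\end{equation}
For $d=1$ this is the irrotational system of \cite{HP}. We abbreviate it as $U_t=\cF(U)+(0,P)$, with $U=(\eta,\psi)$.

We write $|\cdot|_r$ for the norm of $H^r=H^r(\T^d)$ and $\|\cdot\|_r$ for that of $X^r=H^{r+1/2}\times H^r$. The subspace $H^r_0$ consists of the functions with zero mean, and $X^r_0=H_0^{r+1/2}\times H^r$. Since the mean of $\eta$ is conserved, the set of \emph{states} is
\[
\cX^s=\{(\eta,\psi)\in X^s_0:\ \eta>b\ \text{ on }\T^d\}.
\]
It is convex and contains the equilibrium $0$.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $d\ge1$ there is $s_0=s_0(d)$ with the following property. Let $s\ge s_0$ and $T>0$, let $\Omega\subset\T^d$ be open and non-empty, and let $\beta$ satisfy \eqref{eq:bottom}. For all $U_0,U_f\in\cX^s$ there exists
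\[
P\in C([0,T];H^s(\T^d)),\qquad \supp P(t,\cdot)\subset\Omega\quad\text{for all }t\in[0,T],
\]
such that \eqref{eq:WW} has a unique solution $U\in C([0,T];\cX^s)$ with $U(0)=U_0$, and this solution satisfies $U(T)=U_f$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} contains Theorem 1 of \cite{HP} and, in finite depth, the controllability statements of \cite{ABH,Zhu}. Apart from regularity, the two states are only required to have the correct volume and not to touch the bottom. The additive constant in $\psi$ is controlled as well.
\end{remark}

The controls that we construct may be large even for small data. Under the geometric control condition, small data need only small controls, over every bottom.

\begin{theorem}\label{thm:small}
In the setting of Theorem \ref{thm:main}, suppose that every straight line of $\T^d$ meets $\Omega$, as is always the case when $d=1$. There are $\delta,C>0$ such that, if $\|U_0\|_s+\|U_f\|_s\le\delta$, then $P$ can be chosen so that
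\[
\sup_{0\le t\le T}\big(|P(t)|_s+\|U(t)\|_s\big)\le C\big(\|U_0\|_s+\|U_f\|_s\big).
\]
\end{theorem}

\begin{remark}
We do not optimize $s_0$. We treat neither $\kappa=0$ nor the constant vorticity model that is the subject of Theorem 2 of \cite{HP}.
\end{remark}

\section{The Dirichlet--Neumann operator}\label{sec:DNO}

We use the following convention. The integer $\mu\ge d+10$ depends only on $d$, and is enlarged finitely many times. It serves both as the index of a low norm, which is assumed bounded, and as the loss of derivatives on the coefficients in tame estimates. When the index $r$ of such an estimate is at most $5$, the norms of index $r+\mu$ of the coefficients may be replaced by those of index $\mu$, since this only amounts to enlarging $\mu$. With the final value of $\mu$ we put
\[
\sigma=3\mu,\qquad s_0=6\sigma .
\]

\subsection{Tame estimates}
Let $\Delta_\eta$ be the Laplace--Beltrami operator of $\Sigma$ in the coordinates $x$. The principal symbol of $-\Delta_\eta$ is $\ell^2$, where
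\[
\ell(x,\xi)=\big(|\xi|^2-\rho^{-2}(\nabla\eta\cdot\xi)^2\big)^{1/2}.
\]
In the coordinates $(x,z)$, $z=y-\eta(x)$, we have
\begin{equation}\label{eq:flat}
\Delta_{x,y}=\rho^2\partial_z^2-2\nabla\eta\cdot\nabla\partial_z+\Delta-(\Delta\eta)\partial_z,\qquad \partial_N=\rho^2\partial_z-\nabla\eta\cdot\nabla .
\end{equation}
Sharper forms of the next proposition are known \cite{Lan,AM,ABZ,dPN}. We include a proof of the form we need. The operators $T_a$ are recalled in Appendix \ref{app:para}.

\begin{proposition}\label{prop:DN}
Let $\eta-b\ge h_0>0$ and $|\eta|_\mu\le M$. The following hold, with constants depending on $\eta$ only through $h_0$ and $M$.

\emph{(i)} $G(\eta)$ is symmetric, and $\la G(\eta)w,w\ra$ is comparable to $|\nabla w|_{-1/2}^2$. As an operator $H^{1/2}\to H^{-1/2}$ it depends smoothly on $\eta\in C^1$, with bounded derivative, and
\begin{equation}\label{eq:shape}
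\mathrm{d}G(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\Div(V\zeta).
\end{equation}

\emph{(ii)} We have $N:=\rho^{-1}G(\eta)=T_{\ell+n_0}+R$, where $n_0$ is a smooth function of $(\nabla\eta,\nabla^2\eta,\xi)$, homogeneous of degree $0$ in $\xi\neq0$, and
\[
|Rw|_{r+1}\le C_r\big(|w|_r+|\eta|_{r+\mu}|w|_{-2}\big),\qquad r\ge-2 .
\]
\end{proposition}

\begin{proof}
(i) The quadratic form of $G(\eta)$ is the Dirichlet integral, so the first assertion follows from the trace theorem in the strip $-h_0<z<0$. For small $\zeta$, map $D_\eta$ onto $D_{\eta+\zeta}$ by $y\mapsto y+\vartheta(z)\zeta(x)$, where the cutoff $\vartheta$ equals $1$ near $0$ and vanishes for $z\le-h_0/2$. The transported Dirichlet form depends smoothly on $\zeta\in C^1$, and so does its minimum. Formula \eqref{eq:shape} is the classical shape derivative \cite{Lan}. It involves no regularity of the bottom, which this map leaves fixed; see \cite[Sec.~2.3]{ABZ}.

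(ii) Let $\phi$ solve $\Delta_{x,y}\phi=f$, with $\phi|_\Sigma=0$ and the Neumann condition at the bottom, where $f$ is supported in $z\ge-h_0/2$. Poincar\'e's inequality on vertical segments gives $\|\phi\|_{H^1}\lesssim\|f\|_{L^2}$. Boundary regularity for \eqref{eq:flat} on nested strips, together with the tame product estimates, then gives
\begin{equation}\label{eq:ell}
|\partial_N\phi|_n\lesssim\|f\|_{H^{n+1}_{x,z}}+|\eta|_{n+\mu}\|f\|_{L^2},\qquad n\in\mathbb{N}.
\end{equation}
For $\xi\in\mathbb{Z}^d\setminus\{0\}$ put $A=\rho^{-2}(\rho\ell+\ii\nabla\eta\cdot\xi)$ and
\[
\varphi_\xi=\vartheta(z)\,e^{\ii x\cdot\xi+zA}\sum_{j=0}^Ja_j(x,z,\xi),\qquad a_0=1,\quad J=d+10 .
\]
Here $a_j$ is to be a polynomial in $z$, of degree of homogeneity $-j$ under $(z,\xi)\mapsto(z/\lambda,\lambda\xi)$, with $a_j|_{z=0}=0$ for $j\ge1$. Conjugating the Laplacian by the exponential gives $\rho^2\partial_z^2+2\rho\ell\partial_z+L_1+L_0$, where $L_i$ preserves polynomials in $z$ and raises the homogeneity by $i$. With $a_{-1}=0$, the equations
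\[
(\rho^2\partial_z^2+2\rho\ell\partial_z)a_j=-L_1a_{j-1}-L_0a_{j-2}
\]
determine the $a_j$. Their coefficients are smooth functions of $\xi$ and of finitely many derivatives of $\eta$. Since $\operatorname{Re}A\gtrsim|\xi|$, we get
\[
\|\Delta_{x,y}\varphi_\xi\|_{H^n_{x,z}}\lesssim|\xi|^{1-J}\big(|\xi|^n+|\eta|_{n+\mu}\big).
\]
By \eqref{eq:ell}, $Ne^{\ii x\cdot\xi}=(\ell+n_0+\dots+n_{1-J})e^{\ii x\cdot\xi}+e_\xi$, where $n_j$ is homogeneous of degree $j$ and $|e_\xi|_r\lesssim|\xi|^{3-J}(|\xi|^r+|\eta|_{r+\mu})$ for $r\ge0$. The series $\sum\hat w(\xi)e_\xi$ converges absolutely and obeys the bound claimed for $R$. So do the operators with symbols $n_j$, $j\le-1$, and the difference $\mathrm{Op}(\ell+n_0)-T_{\ell+n_0}$, by \eqref{eq:OpT}.
\end{proof}

By (i), (ii) and the ellipticity of $\ell$, the map $G(\eta):H^{r+1}_0\to H^r_0$ is an isomorphism for $r\ge0$, with bounds depending on $h_0$ and $|\eta|_{r+\mu}$. Iterating \eqref{eq:shape} expresses every derivative of $G$ through $G$ itself, products and derivatives in $x$. Hence, for $\eta-b\ge h_0$, $\|U\|_\mu\le M$, $r\ge0$ and $0\le j\le6$,
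\begin{align}
\|\cF^{(j)}(U)[u_1,\dots,u_j]\|_r&\lesssim\sum_i\|u_i\|_{r+\mu}\prod_{l\ne i}\|u_l\|_\mu+(1+\|U\|_{r+\mu})\prod_l\|u_l\|_\mu,\label{eq:tameF}\\
\|\cF'(U)u\|_{r-2}&\lesssim\|u\|_r+\|U\|_{r+\mu}\|u\|_0 .\label{eq:tameF1}
\end{align}
Each term of $\cF$ satisfies these bounds separately.

\subsection{Unique continuation and Runge approximation}

\begin{lemma}\label{lem:Runge}
Let $\eta\in H^{4\sigma}$ with $\eta>b$, and let $\omega\subset\T^d$ be open and non-empty. If $v\in H^{-\sigma}$ and $v=G(\eta)v=0$ in $\omega$, then $v=0$. Equivalently,
\[
\{G(\eta)F+f:\ F,f\in C_c^\infty(\omega)\}\quad\text{is dense in }H^\sigma(\T^d).
\]
\end{lemma}

\begin{proof}
Here $G(\eta)v$ is defined by transposition, and the equivalence is the Hahn--Banach theorem. Let $O=\{y>b(x)\}$ and $m=\sigma+1$. For $f\in C_c^\infty(O)$ let $\phi_f$ solve $\Delta_{x,y}\phi_f=f$ in $D_\eta$, with $\phi_f|_\Sigma=0$ and the Neumann condition at the bottom. By boundary regularity, $\la\varphi,f\ra:=\la v,\partial_N\phi_f\ra$ defines a distribution $\varphi$ of order at most $m$ on $O$. It vanishes above $\Sigma$. If $f=\Delta_{x,y}\Theta$, then $\Theta-\phi_f$ is the harmonic extension of $\Theta|_\Sigma$. Thus
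\begin{equation}\label{eq:Green}
\la\varphi,\Delta_{x,y}\Theta\ra=\big\la v,\partial_N\Theta-G(\eta)(\Theta|_\Sigma)\big\ra,\qquad\Theta\in C_c^{m+2}(O).
\end{equation}
Let $\Sigma'$ be the part of $\Sigma$ over $\T^d\setminus\omega$. By \eqref{eq:Green} and the hypothesis, $\varphi$ is harmonic in the connected open set $O\setminus\Sigma'$. It therefore vanishes there, and $\supp\varphi\subset\Sigma$.

Given $\phi\in C^\infty(\T^d)$, take $\Theta=\sum_{j=1}^{m+2}\Theta_j(x)z^j$ near $\Sigma$, with $\Theta_1=\rho^{-2}\phi$. By \eqref{eq:flat} we can choose the other $\Theta_j$ successively so that $\Delta_{x,y}\Theta=O(z^{m+1})$. Since $\eta\in C^{2m+4}$, we have $\Theta\in C^{m+2}$. All derivatives of $\Delta_{x,y}\Theta$ of order at most $m$ vanish on $\supp\varphi$, so the left side of \eqref{eq:Green} is zero \cite[Theorem 2.3.3]{Hor}. The right side is $\la v,\phi\ra$.
\end{proof}

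\section{Symmetrization and the Cauchy problem}\label{sec:symm}

To treat short times and large velocities together, we consider
\begin{equation}\label{eq:resc}
\partial_\tau U=\alpha\cF_\eps(U)+f,\qquad 0\le\tau\le1,\qquad 0<\alpha\le\eps\le1,
\end{equation}
where $\cF_\eps$ is $\cF$ with $(g,\kappa)$ replaced by $(\eps^2g,\eps^2\kappa)$. A pair $(\eta,\psi)$ solves \eqref{eq:WW} on $[0,\alpha\eps]$ if and only if $(\eta,\eps\psi)$, as a function of $\tau=t/(\alpha\eps)$, solves \eqref{eq:resc} with $f=(0,\alpha\eps^2P)$.

\subsection{The linearized system}
Let $\Var_rU$ be the total variation of $U:[0,1]\to X^r$, and let $[U]_r=1+\sup_\tau\|U\|_r+\Var_rU$. In this subsection $U\in H^1(0,1;X^r)$ for all $r$, and
\begin{equation}\label{eq:H}
\eta-b\ge h_0,\qquad\sup_\tau\|U\|_\mu\le M,\qquad\Var_\mu U\le M\eps .
\end{equation}
We do not assume that $U$ is a solution. Implicit constants depend on $h_0$, $M$ and the Sobolev index, but not on $\alpha,\eps$. We put
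\[
k(\tau)=\eps^{-1}(\alpha+\|\partial_\tau U\|_\mu),\qquad k_r(\tau)=k(\tau)[U]_{r+\mu}+\eps^{-1}\|\partial_\tau U\|_{r+\mu},
\]
so that $\int_0^1k\le1+M$ and $\int_0^1k_r\lesssim\eps^{-1}[U]_{r+\mu}$.

For a variation $u=(\zeta,\phi)$, we use the normal displacement and the good unknown of Alinhac (see \cite{Lan,AM}):
\[
W=(v,w)=\cT u:=(\eps\zeta/\rho,\ \phi-B\zeta).
\]
By \eqref{eq:shape}, the variation of $G(\eta)\psi$ is $\dot G=G(\eta)w-\Div(V\zeta)$, and that of $Q$ is $-V\cdot\nabla w-(V\cdot\nabla B)\zeta+B\dot G$. The variation of $\Div(\nabla\eta/\rho)$ is $(\Delta_\eta+c_\eta)(\zeta/\rho)$, where $c_\eta$ is a smooth function of the derivatives of $\eta$ of order at most three. It follows that $\cT(\partial_\tau-\alpha\cF_\eps'(U))=\cL\cT$, where
\begin{equation}\label{eq:L}
\cL W=(\partial_\tau+\alpha V\cdot\nabla)W-\alpha\eps\,(Nw,\ \kappa\Delta_\eta v)+(a_1v,\ a_2v),
\end{equation}
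\[
a_1=\rho^{-1}\big(\partial_\tau\rho+\alpha\Div(\rho V)\big),\qquad a_2=\eps^{-1}\rho\,(\partial_\tau B+\alpha V\cdot\nabla B)+\alpha\eps(g\rho-\kappa c_\eta).
\]
The form $\varsigma(W,W')=\int\rho\,(wv'-vw')\di x$ is bounded on $X^r\times X^{-r-1/2}$ for $|r|\le1$. Since $\rho N$ and $\rho\Delta_\eta$ are symmetric,
\begin{equation}\label{eq:sympl}
\frac{\mathrm{d}}{\mathrm{d}\tau}\varsigma(W,W')=\varsigma(\cL W,W')+\varsigma(W,\cL W').
\end{equation}

\begin{lemma}\label{lem:comm}
Let $q$ be either $\ell^m$, or a fixed smooth symbol, homogeneous of degree $m$ and independent of $\tau$. If $r\ge-2$ and $|r-m|\le1$, then
\begin{gather*}
[\cL,T_q]W=-\ii\alpha\eps\big(-T_{\{\ell,q\}}w,\ 2\kappa T_{\ell\{\ell,q\}}v\big)+e,\\
\|e\|_{r-m}\lesssim k\|W\|_r+k_r\|W\|_{-2}.
\end{gather*}
In particular $[\cL,T_{\ell^m}]W=e$.
\end{lemma}

\begin{proof}
Let $\ell^2+l_1$ be the full symbol of $-\Delta_\eta$. By Proposition \ref{prop:DN} and \eqref{eq:OpT},
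\begin{equation}\label{eq:Lpara}
\cL W=(\partial_\tau+\alpha T_{\ii V\cdot\xi})W+\alpha\eps\big(-T_{\ell+n_0}w,\ \kappa T_{\ell^2+l_1}v\big)+\mathcal{R}W,
\end{equation}
with $\|\mathcal{R}W\|_r\lesssim k\|W\|_r+k_r\|W\|_{-2}$. This bounds $T_q\mathcal{R}W$. It also bounds $\mathcal{R}T_qW$, because $k_{r-m}$ may be replaced by $k$. The commutator of $T_q$ with $\partial_\tau+\alpha T_{\ii V\cdot\xi}$ has order $m$ and norm $O(k)$. Finally, $[T_{\ell+n_0},T_q]+\ii T_{\{\ell,q\}}$ has order $m-1$, and $[T_{\ell^2+l_1},T_q]+2\ii T_{\ell\{\ell,q\}}$ has order $m$. In their respective positions in the matrix, both map $X^r$ to $X^{r-m}$.
\end{proof}

\begin{proposition}\label{prop:energy}
Let $r\ge-2$ and $\tau_0\in[0,1]$. The Cauchy problem for $\partial_\tau u-\alpha\cF_\eps'(U)u=f$ with data at $\tau_0$ is well posed in $X^r$, and
\begin{equation}\label{eq:energy}
\sup_\tau\|u\|_r\lesssim\eps^{-2}\big(I_r+[U]_{r+\mu}I_{-2}\big),\qquad I_r:=\|u(\tau_0)\|_r+\|f\|_{L^1X^r}.
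\end{equation}
The same holds if $U$ satisfies \eqref{eq:H} and has finitely many jumps in $\tau$.
\end{proposition}

\begin{proof}
Let $\mathcal{E}(W)=-\kappa\la\rho\Delta_\eta v,v\ra+\la G(\eta)w,w\ra$. When we differentiate $\mathcal{E}$ using \eqref{eq:L}, the two terms $\pm2\alpha\eps\kappa\la G(\eta)w,\Delta_\eta v\ra$ cancel. The transport terms are $O(\alpha\|W\|_{1/2}^2)$. For $v$ this is an integration by parts. For $w$ it holds because $[G(\eta),V\cdot\nabla]$ maps $H^{1/2}$ to $H^{-1/2}$, by Proposition \ref{prop:DN}(ii). Proposition \ref{prop:DN}(i) bounds $\partial_\tau G(\eta)$. Hence
\[
\Big|\frac{\mathrm{d}}{\mathrm{d}\tau}\mathcal{E}(W)\Big|\lesssim\big(k\|W\|_{1/2}+\|\cL W\|_{1/2}\big)\|W\|_{1/2}.
\]
By ellipticity, $\mathcal{E}_r=\mathcal{E}(T_{\ell^{r-1/2}}W)+\|W\|_{r-2}^2$ is comparable to $\|W\|_r^2$. Lemma \ref{lem:comm} and \eqref{eq:Lpara} give
\[
|\mathcal{E}_r'|\lesssim k\,\mathcal{E}_r+\big(\|\cL W\|_r+k_r\|W\|_{-2}\big)\mathcal{E}_r^{1/2}.
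\]
Apply Gronwall's lemma first for $r=-2$, where $k_r$ may be replaced by $k$, and then for general $r$. One factor $\eps^{-1}$ comes from $\int k_r$ and one from $\cT^{-1}$, which gives \eqref{eq:energy}. For existence, add $\nu\la D\ra^2$ to $\cL$ (with the opposite sign for $\tau<\tau_0$). By G\aa rding's inequality the estimates are uniform in $\nu\in(0,1]$, and we let $\nu\to0$.

If $U$ has jumps, we solve on each subinterval in turn. To get \eqref{eq:energy}, apply it to mollifications of $U$ in $\tau$ and pass to the limit. Mollification preserves \eqref{eq:H} and does not increase $[U]_{r+\mu}$.
\end{proof}

\subsection{Solutions near an approximate solution}
Let
\[
E_a=C([0,1];X_0^a)\cap H^1(0,1;X_0^{a-2}),
\]
and let $S_j$ be the Fourier truncation to $|\xi|\le2^j$.

\begin{proposition}\label{prop:stab}
Given $h_0,M>0$, there are $\delta,C>0$ such that the following holds for all $0<\alpha\le\eps\le1$ and $s\ge\sigma$. Let $\bar U\in H^1(0,1;X_0^{3\sigma})$ satisfy
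\[
\bar\eta-b\ge h_0,\qquad\sup_\tau\|\bar U\|_{3\sigma}\le M,\qquad\Var_{3\sigma}\bar U\le M\eps .
\]
Let $U_0\in X_0^s$ and $f\in L^2(0,1;X_0^s)$, and suppose that
\[
\mathrm{err}:=\|U_0-\bar U(0)\|_\sigma+\|\partial_\tau\bar U-\alpha\cF_\eps(\bar U)-f\|_{L^2X^\sigma}<\delta\eps^4 .
\]
Then \eqref{eq:resc} has a solution $U\in E_s$ with values in $\cX^s$ such that $U(0)=U_0$ and $\|U-\bar U\|_{E_\sigma}\le C\eps^{-2}\,\mathrm{err}$. Solutions of \eqref{eq:resc} in $E_\sigma$ are determined by their initial value.

If $\bar U$ is smooth in $x$, it may also have finitely many jumps. In that case $\partial_\tau\bar U$ is computed between the jumps, and $U$ solves \eqref{eq:resc} between them and has the same jumps as $\bar U$.
\end{proposition}

\begin{proof}
The difference $u$ of two solutions solves the equation linearized at one of them, with a source bounded in $X^0$ by $C\|u\|_\mu^2\le C\|u\|_0\|u\|_{2\mu}$. For $r=0$, estimate \eqref{eq:energy} involves only norms of index $\mu$ of $U$, so it extends to $U\in E_\sigma$. Gronwall's lemma gives $u=0$.

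Suppose that $\bar U$ is smooth in $x$. We apply Theorem \ref{thm:NM} to
\[
\Phi(u)=\big(\partial_\tau u-\alpha\cF_\eps(\bar U+u)+\alpha\cF_\eps(\bar U),\ u(0)\big),\qquad F_a=L^2(0,1;X_0^a)\times X_0^a .
\]
The bound on $\Phi''$ is \eqref{eq:tameF}, and $\mathsf{M}\lesssim1$. If $\|u\|_{E_{\mu+2}}\le\delta_1:=c\eps$ with $c$ small, then $\bar U+u$ satisfies \eqref{eq:H} with $h_0/2$ and $M+1$. So \eqref{eq:energy} and \eqref{eq:tameF1} provide the inverse of $\Phi'(u)$, with $\mathsf{L}\lesssim\eps^{-2}$. These bounds on $\mathsf{L}$ and $\mathsf{M}$ involve only $[\bar U]_{2\sigma+\mu}$. Hence we can solve
\[
\Phi(u)=\big(f-\partial_\tau\bar U+\alpha\cF_\eps(\bar U),\ U_0-\bar U(0)\big)
\]
when $\mathrm{err}<\delta\eps^4$, and we take $U=\bar U+u$. In general, apply this to $S_j\bar U$ for large $j$. By uniqueness the solution does not depend on $j$, and we let $j\to\infty$ in the estimate.
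\end{proof}

\section{Approximate controllability}\label{sec:approx}

From now on $s\ge s_0$ and $K=\T^d\setminus\Omega$. A \emph{control} on $[0,t]$ is a function $P\in C([0,t];H^s)$ that is supported in a compact subset of $\Omega$ and vanishes at times $0$ and $t$. Controls can be concatenated. For $U\in\cX^s$, let $\sR_T(U)$ be the closure in $\cX^s$, \emph{for the norm of $X^\sigma$}, of the set of states to which a control steers $U$ in time at most $T$, along a solution continuous in $\cX^s$.

Apply Proposition \ref{prop:stab} with $\eps=1$ and $\bar U$ a controlled trajectory, on time intervals of length at most $1$. It shows that a given control can be used for all initial states in $\cX^s$ that are $X^\sigma$-close to the original one, and that the final states are then $X^\sigma$-close. Therefore
\begin{equation}\label{eq:trans}
U'\in\sR_T(U),\quad U''\in\sR_{T'}(U')\quad\Longrightarrow\quad U''\in\sR_{T+T'}(U).
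\end{equation}
The goal of this section is the following.

\begin{proposition}\label{prop:approx}
For all $T>0$ and $U\in\cX^s$ we have $\sR_T(U)=\cX^s$.
\end{proposition}

\subsection{Pressure impulses}

\begin{lemma}\label{lem:kick}
Let $(\eta,\psi),(\eta,\psi')\in\cX^s$ with $\psi'>\psi$ on $K$. Then $(\eta,\psi')\in\sR_T(\eta,\psi)$ for every $T>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: one impulse.} Let $f\in C_c^\infty(\Omega)$, and let $\vartheta$ increase from $0$ to $1$ with $\vartheta'\in C_c^\infty(0,1)$. Apply Proposition \ref{prop:stab} with $\eps=1$, $\bar U=(\eta,\psi+\vartheta(\tau)f)$ and source $(0,\vartheta'f)$. Here $\mathrm{err}=O(\alpha)$. Letting $\alpha\to0$ gives $(\eta,\psi+f)\in\sR_T(\eta,\psi)$ for every $T>0$.

\emph{Step 2: two opposite impulses.} Let $F,f\in C_c^\infty(\Omega)$. We let the state $(\eta,\psi+F/\eps)$ evolve with $P=0$ for a time $\eps^2$. This is \eqref{eq:resc} with $\alpha=\eps$, no source, and $U_0=(\eta,F+\eps\psi)$. Let
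\[
\bar U(\tau)=\sum_{j=0}^4(\eps\tau)^jU_j,\qquad U_1=\cF_\eps(U_0),
\]
be the Taylor polynomial of the formal solution. By \eqref{eq:tameF}, the $U_j$ are bounded in $X^{s-4\mu}_0\subset X^{3\sigma}_0$ uniformly in $\eps$, and $\mathrm{err}=O(\eps^5)$. So for small $\eps$ the solution exists in $\cX^s$, and in $X^\sigma$ we have
\[
U(1)=\bar U(1)+O(\eps^3)=\big(\eta+O(\eps),\ F+\eps\psi+\eps Q(\eta,F)+O(\eps^2)\big).
\]
In the original variables, the final state is $(\eta,F/\eps+\psi+Q(\eta,F))+O(\eps)$. By Step 1 we may add $F/\eps$ to the potential before this evolution, and $f-F/\eps$ after it. By \eqref{eq:trans}, $\sR_T(\eta,\psi)$ contains states arbitrarily close in $X^\sigma$ to $(\eta,\psi+Q(\eta,F)+f)$.

\emph{Step 3: choice of $F$.} The set $\{\psi'\le\psi\}$ is a compact subset of $\Omega$, so by Step 1 we may assume that $\psi'>\psi$ everywhere. Lemma \ref{lem:Runge} gives $F_n,f_n\in C_c^\infty(\Omega)$ with $G(\eta)F_n+f_n\to\rho\sqrt{2(\psi'-\psi)}$ in $H^\sigma$. Then
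\[
\frac{(G(\eta)F_n+f_n)^2}{2\rho^2}\longrightarrow\psi'-\psi\quad\text{in }H^\sigma .
\]
The left side differs from $Q(\eta,F_n)$ by a function of $H^\sigma$ with compact support in $\Omega$. Such a function is a limit of elements of $C_c^\infty(\Omega)$, and we conclude by Step 2.
\end{proof}

We can now imitate any pressure that is positive on $K$. Below, constants are identified with constant potentials.

\begin{lemma}\label{lem:track}
Let $T\le1$, and let $U=(\eta,\psi):[0,T]\to\cX^{4\sigma}$ be a Lipschitz solution of \eqref{eq:WW} with $\eta(0),\eta(T)\in H^{s+1/2}$. Suppose that its pressure $p$, whose support is unrestricted, satisfies $p\ge c>0$ on $K$ for almost every $t$. If $c_0<\min\psi(0)$ and $c_1>\max\psi(T)$, then $(\eta(T),c_1)\in\sR_{2T}(\eta(0),c_0)$.
\end{lemma}

\begin{proof}
Use the time $\tau=t/T$, so that $\alpha=T$ and $\eps=1$. By \eqref{eq:tameF}, $p\in L^\infty H^{3\sigma}$. Put
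\[
\bar U_n(\tau)=S_n\Big(\eta(\tau),\ \psi(\tau)-T\int_{\lfloor n\tau\rfloor/n}^\tau p\di\tau'\Big),\qquad 0\le\tau<1 .
\]
These functions are smooth in $x$. Their size and variation in $X^{3\sigma}$ are bounded independently of $n$, and they converge uniformly to $U$ in $X^{2\sigma}$. Between the jumps, $\partial_\tau\bar U_n=TS_n\cF(U)$, so $\partial_\tau\bar U_n-T\cF(\bar U_n)\to0$ in $L^2X^\sigma$. The jumps affect only the potential. They equal $TS_n\int_{(j-1)/n}^{j/n}p$, and for large $n$ they are all positive on $K$.

Proposition \ref{prop:stab} gives a path $U_n$ in $\cX^s$ that starts at $(\eta(0),S_n\psi(0))$, has these jumps, and solves the system without pressure between them. Its endpoint $(\eta_n,\psi_n)$ tends to that of $U$ in $X^\sigma$. By Lemma \ref{lem:kick}, each jump takes arbitrarily little time. For large $n$ the same is true of the passages from $c_0$ to $S_n\psi(0)$ and from $\psi_n$ to $c_1$. By \eqref{eq:trans}, $(\eta_n,c_1)\in\sR_{2T}(\eta(0),c_0)$, and we let $n\to\infty$.
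\end{proof}

\subsection{A pump}
Adding $Ct$ to $\psi$ adds $C$ to the pressure. So Lemma \ref{lem:track} suffices if $\psi$ is considered modulo constants. To lower the constant we use the Bernoulli effect of a current.

\begin{lemma}\label{lem:pump}
There is a path of states $(\eta,\psi)$, smooth in $(t,x)$ and $2\pi$-periodic in $t$, such that $\eta_t=G(\eta)\psi$, $\eta=0$ near $K$, and $\psi_t-Q(\eta,\psi)>0$ on $\R\times K$.
\end{lemma}

\begin{proof}
Let $\omega$ be a ball with closure in $\Omega$. The operator $G_0=G(0)$ differs from $|D|$ by a smoothing operator, since harmonic functions are smooth on a horizontal plane slightly below $y=0$. Thus $G_0$ and $G_0^{-1}$ (extended by zero on constants) are classical pseudodifferential operators.

\emph{Step 1: the current.} For $J\in L^2(\omega;\R^d)$ let $\Psi_J=G_0^{-1}\Div J$. By pseudolocality, $J\mapsto\nabla\Psi_J|_K$ is continuous with values in $C(K)$. Choose $\phi\in C^\infty(\T^d)$ without critical points in $K$, by moving those of a Morse function into $\Omega$ with a diffeomorphism. Lemma \ref{lem:Runge} gives $F,f\in C_c^\infty(\omega)$ with $G_0(\phi+F)-f$ arbitrarily small in $H^\sigma$. The mean of $f$ is then small, so we may take it to be zero. Hence $f=\Div J$ with $J\in C_c^\infty(\omega;\R^d)$, and
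\begin{equation}\label{eq:current}
\nabla\Psi_J\ne0\quad\text{on }K .
\end{equation}
Condition \eqref{eq:current} is open in $L^2(\omega;\R^d)$. Approximating $J$ by step functions, we may assume that
\[
J=\tfrac12\chi^2\nabla S .
\]
Here $\chi$ is smooth and supported in finitely many disjoint closed cubes of $\omega$, and $S\in C^\infty(\T^d)$ is affine, with $|\nabla S|=1$, near each cube.

\emph{Step 2: the waves.} Fix $\chi_1\in C_c^\infty(\omega)$ with integral $1$. For large $\lambda$ put
\[
Y=\chi e^{\ii\lambda S}-\chi_1\int\chi e^{\ii\lambda S}\di x,\qquad\gamma=\operatorname{Re}(e^{-\ii t}Y)=\chi\cos(\lambda S-t)+O(\lambda^{-\infty}).
\]
Let $\eta=a\gamma$ and $\psi=G(\eta)^{-1}\eta_t$, where $a=\lambda^{-m}$ and $m$ is a large integer to be fixed. By Taylor's formula in $a$ and the bounds of Sec.~\ref{sec:DNO},
\begin{equation}\label{eq:pumpexp}
\psi=\sum_{j=1}^4a^j\psi_j+O(a^5\lambda^C)\quad\text{in }C^1(\R\times\T^d),
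\end{equation}
where $C$ and the $\psi_j$ do not depend on $m$. By \eqref{eq:shape}, $\psi_j$ is a finite sum of terms obtained from $\gamma_t$ by applying $G_0^{\pm1}$, derivatives in $x$, and $j-1$ multiplications by $\gamma$ or its derivatives. In particular,
\begin{equation}\label{eq:psi12}
G_0\psi_1=\gamma_t,\qquad G_0\psi_2=G_0(\gamma\gamma_t)+\Div(\gamma\nabla\psi_1).
\end{equation}

For $n\in\mathbb{Z}$, let $\mathcal{W}_n$ be the class of families $e^{\ii n\lambda S}A_\lambda(x)$ with the following two properties. For some $C$, the family $\lambda^{-C}A_\lambda$ is bounded in $C^\infty(\T^d)$. If $n\neq0$, then $A_\lambda=O(\lambda^{-\infty})$ in $C^\infty_{\rm loc}(\T^d\setminus\supp\chi)$. Multiplication by $Y$ or its derivatives maps $\mathcal{W}_n$ to $\mathcal{W}_{n+1}$, and their conjugates map it to $\mathcal{W}_{n-1}$. Classical pseudodifferential operators preserve $\mathcal{W}_n$. This is clear for $n=0$. For $n\ne0$, localize near one cube and expand the symbol at $\xi=n\lambda\nabla S$: up to an arbitrarily high negative power of $\lambda$, the operator acts on $A_\lambda$ as a differential operator. Therefore
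\[
\psi_j=\sum_{|n|\le j}e^{-\ii nt}\psi_{j,n},\qquad\psi_{j,n}\in\mathcal{W}_n,\qquad\psi_{1,0}=0 .
\]
All the terms that depend on $t$ are thus $O(\lambda^{-\infty})$ near $K$.

The same expansion gives $\nabla\psi_1=\chi\cos(\lambda S-t)\nabla S+O(\lambda^{-1})$. So the time average of $\gamma\nabla\psi_1$ tends to $J$ in $L^2(\omega;\R^d)$. Averaging \eqref{eq:psi12}, we find $\nabla\psi_{2,0}\to\nabla\Psi_J$ uniformly on $K$. Fix $m$ large. As $\lambda\to\infty$, \eqref{eq:pumpexp} gives
\[
\nabla\psi=a^2(\nabla\Psi_J+o(1)),\qquad\psi_t=o(a^4)\qquad\text{on }\R\times K .
\]
Near $K$ we have $\eta=0$ and $G(\eta)\psi=\eta_t=0$, so $Q=-\frac12|\nabla\psi|^2$ there. By \eqref{eq:current}, any large $\lambda$ will do.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $T\le1$. The system is invariant under adding constants to $\psi$.

Let $(\eta_0,0),(\eta_1,0)\in\cX^s$. Consider $\eta=\eta_0+t(\eta_1-\eta_0)/T$ and $\psi=G(\eta)^{-1}\eta_t+C'(1+t)$. For large $C'$, Lemma \ref{lem:track} applies with $c_0=0$. So there is $C=C(\eta_0,\eta_1,T)$ such that
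\begin{equation}\label{eq:move}
(\eta_1,c+C)\in\sR_{2T}(\eta_0,c)\qquad\text{for all }c\in\R .
\end{equation}

Next, let $(\eta^\flat,\psi^\flat)$ be given by Lemma \ref{lem:pump}, with $\psi_t^\flat-Q(\eta^\flat,\psi^\flat)\ge2c_\flat>0$ on $K$. For $\nu$ a large multiple of $2\pi/T$, and $C'>\max|\psi^\flat|$, the path
\[
\big(\eta^\flat(\nu t),\ \nu\psi^\flat(\nu t)+C'\nu-c_\flat\nu^2t\big)
\]
solves \eqref{eq:WW} with a pressure at least $c_\flat\nu^2$ on $K$. Its potential is positive at $t=0$, and at most $2C'\nu-c_\flat\nu^2T$ at $t=T$. Lemma \ref{lem:track} gives
\begin{equation}\label{eq:lower}
(\eta^\flat(0),c')\in\sR_{2T}(\eta^\flat(0),c)\qquad\text{for all }c,c'\in\R .
\end{equation}

To go from $(\eta_0,\psi_0)$ to $(\eta_1,\psi_1)$, first raise $\psi_0$ to a constant by Lemma \ref{lem:kick}, and move to $\eta^\flat(0)$ by \eqref{eq:move}. Then use \eqref{eq:lower} to lower the constant so much that, after moving to $\eta_1$ by \eqref{eq:move}, it is below $\min\psi_1$. Finally, apply Lemma \ref{lem:kick} again. This takes time at most $7T$, and $T$ is arbitrary.
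\end{proof}

\section{A surface satisfying the geometric control condition}\label{sec:geom}

\begin{proposition}\label{prop:geom}
There is $\eta_*\in C^\infty(\T^d)$, with zero mean and $\eta_*>b$, such that every complete geodesic of the graph of $\eta_*$ passes over $\Omega$.
\end{proposition}

Fix $x_0\in\Omega$, and give $\mathcal{M}=(\T^d\setminus\{x_0\})\times\R$ the flat metric. We call a submersion $F:\mathcal{M}\to\R^m$ \emph{non-trapping} if no fibre of $F$ has a unit speed geodesic, defined on $\R$, that stays in the compact set $K\times[-1,1]$.

\begin{lemma}\label{lem:wrinkle}
If $m\ge2$ and $F=(F_1,\dots,F_m)$ is non-trapping, then so is the submersion
\[
F^n=\big(F_1,\dots,F_{m-2},\ F_{m-1}-n^{-1/2}\sin(nF_m)\big)
\]
for all large $n$.
\end{lemma}

\begin{proof}
Suppose that, for infinitely many $n$, a fibre of $F^n$ has a geodesic $\gamma=\gamma_n$ as above. Put $f=F\circ\gamma$. The constants below do not depend on $n$.

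The components $f_1,\dots,f_{m-2}$ and $f_{m-1}-n^{-1/2}\sin(nf_m)$ are constant, and $|f_{m-1}'|\le C$. Whenever $f_m$ crosses an interval of length $2\pi/n$, the variation of $f_{m-1}$ is at least $4n^{-1/2}$. Hence, for any choice of the time origin,
\begin{equation}\label{eq:slow}
|f(t)-f(0)|\le C(1+|t|)n^{-1/2}.
\end{equation}

Let $\Pi$ be the field of orthogonal projections onto $\ker\mathrm{d}F$. Write $\gamma'=v+e$ with $v=\Pi\gamma'$. Then $e=R(\gamma)f'$, where $R=\mathrm{d}F^*(\mathrm{d}F\,\mathrm{d}F^*)^{-1}$. Since $f_m$ is bounded on $\R$ and $|f'|\le(1+\sqrt n)|f_m'|$, we can choose the time origin so that $|e(0)|\le1/n$.

The space $\ker\mathrm{d}F$ is tangent to the fibres of $F^n$, so $\Pi\gamma''=0$. Thus
\begin{equation}\label{eq:vprime}
v'=(\partial_{\gamma'}\Pi)\gamma',
\end{equation}
and $(\gamma,v)$ is Lipschitz uniformly in $n$. Using $|v|^2+|e|^2=1$ and $\Pi(\partial\Pi)\Pi=0$, we get
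\[
(|e|^2)'=-2v\cdot(\partial_v\Pi)e-2v\cdot(\partial_e\Pi)e=A(\gamma,v)\cdot f'+O(|e|^2),
\]
where $A$ is smooth and independent of $n$. Integrating by parts and using \eqref{eq:slow}, we see that $\int_0^tA(\gamma,v)\cdot f'\to0$ locally uniformly in $t$ as $n\to\infty$. By Gronwall's lemma, $e\to0$ locally uniformly.

Along a subsequence, $(\gamma_n,v_n)$ therefore converges locally uniformly to $(\gamma,\gamma')$, where $\gamma$ is a unit speed curve in $K\times[-1,1]$ with $\gamma'=\Pi\gamma'$. This curve lies in a fibre of $F$. It satisfies \eqref{eq:vprime} with $v=\gamma'$, so $\Pi\gamma''=0$ and it is a geodesic of that fibre. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geom}]
By a theorem of Hirsch \cite{Hir}, an open parallelizable $d$-manifold can be immersed in $\R^d$. So there is a smooth immersion $\Theta:\T^d\setminus\{x_0\}\to\R^d$; see \cite{Fer} for an explicit construction. The submersion $(y,\Theta(x)):\mathcal{M}\to\R^{d+1}$ has discrete fibres, so it is non-trapping. Apply Lemma \ref{lem:wrinkle} $d$ times. We obtain a smooth function $\vartheta$ on $\T^d\setminus\{x_0\}$ such that $y-n^{-1/2}\sin(n\vartheta(x))$ is non-trapping for all large $n$.

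Multiply $n^{-1/2}\sin(n\vartheta)$ by a cutoff with values in $[0,1]$, equal to $0$ near $x_0$ and to $1$ near $K$, and subtract the mean. No complete geodesic of the graph of the resulting function $\eta_*$ stays over $K$. Since $|\eta_*|\le2n^{-1/2}$, we have $\eta_*>b$ for large $n$.
\end{proof}

\section{Observability}\label{sec:obs}

Fix $\eta_*$ with the properties stated in Proposition \ref{prop:geom}, and let $\ell_*$ be the corresponding symbol $\ell$. The Hamiltonian flow $\Gamma_t$ of $\ell_*$ is the geodesic flow. Every forward geodesic passes over $\Omega$, since otherwise its limit set would contain a complete geodesic over $K$. By compactness there are $\chi_0\in C_c^\infty(\Omega)$ and $L,c>0$ with $L^{-1}\int_0^L\chi_0^2\circ\Gamma_t\di t\ge c$. An integration by parts shows that
\[
q=\ell_*^{-1/2}\int_0^L(1-t/L)\,\chi_0^2\circ\Gamma_t\di t
\]
satisfies $\{\ell_*,q\}\ge\ell_*^{-1/2}(c-\chi_0^2)$. The symbol $-q(x,-\xi)$ satisfies the same inequality. We replace $q$ by its odd part, so that $T_{\ii q}$ is a real operator. For $C_1$ large, $c_1>0$ small, and all $\eta$ close to $\eta_*$ in $C^2$,
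\begin{equation}\label{eq:escape}
\begin{aligned}
\rho\{\ell,q\}+C_1\chi_0^2\,\ell\,|\xi|^{-3/2}&\ge c_1|\xi|^{-1/2},\\
2\kappa\rho\ell\{\ell,q\}+C_1\chi_0^2\,|\xi|^{1/2}&\ge c_1|\xi|^{1/2}.
\end{aligned}
\end{equation}

Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\supp\chi_0$, and let $\theta(\tau)=\tau(1-\tau)$. In this section and the next, $\eps=1$, and $U\in\bigcap_aE_a$ satisfies
\begin{equation}\label{eq:near}
\alpha+\sup_\tau\|U-(\eta_*,0)\|_\mu+\Var_\mu U\le\alpha_0,
\end{equation}
where $\alpha_0$ is so small that \eqref{eq:H} and \eqref{eq:escape} hold. Note that $\int_0^1k\le\alpha_0$. Constants denoted by $C_\alpha$ may depend on $\alpha$ but not on $U$. The other constants depend on none of $\alpha$, $\alpha_0$, $U$.

The next estimate plays the role of the weak observability inequality of \cite{Zhu}. We prove it by the positive commutator method.

\begin{proposition}\label{prop:obs}
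For every $Y=(v,w)$ in $H^1(0,1;X^2)$,
\[
\int_0^1\theta\|Y\|_{-1/4}^2\di\tau\le C\int_0^1\theta|\chi v|_{1/4}^2\di\tau+C_\alpha\big(\|Y\|_{L^\infty X^{-1/2}}+\|\cL Y\|_{L^1X^{-1/2}}\big)^2 .
\]
\end{proposition}

\begin{proof}
Let $Z=\chi_0\la D\ra^{-3/2}\chi_0$ and
\[
I=\varsigma(T_{\ii q}Y,Y)+C_1\la Zv,w\ra,\qquad\text{so that }|I|\lesssim\|Y\|_{-1/2}^2 .
\]
We differentiate the first term using \eqref{eq:sympl} and Lemma \ref{lem:comm} with $r=m=-\frac12$, and the second using \eqref{eq:L}. This gives
\begin{align*}
I'={}&\alpha\big\la(\rho T_{\{\ell,q\}}+C_1ZN)w,w\big\ra+2\alpha\kappa\big\la\rho T_{\ell\{\ell,q\}}v,v\big\ra+\alpha\kappa C_1\la Zv,\Delta_\eta v\ra\\
&+O\big(k\|Y\|_{-1/2}^2+\|\cL Y\|_{-1/2}\|Y\|_{-1/2}\big).
\end{align*}
Since $\Delta_\eta$ is local, $|\la Zv,\Delta_\eta v\ra|\lesssim|\chi v|_{1/4}^2$. By \eqref{eq:escape} and G\aa rding's inequality, the first line is at least
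\[
\alpha\big(c\|Y\|_{-1/4}^2-C|\chi v|_{1/4}^2-C\|Y\|_{-1/2}^2\big).
\]
Multiply by $\theta/\alpha$, integrate, and use $\int\theta I'=-\int\theta'I$.
\end{proof}

\section{Controllability}\label{sec:control}

\subsection{The HUM operator}
Given $u_1\in X^r$, let $u^\sharp=(\zeta^\sharp,\phi^\sharp)$ and $u$ solve
\begin{equation}\label{eq:HUM}
\begin{aligned}
\partial_\tau u^\sharp-\alpha\cF'(U)u^\sharp&=0,& u^\sharp(1)&=u_1,\\
\partial_\tau u-\alpha\cF'(U)u&=(0,\theta\chi p),& u(0)&=0,\qquad p:=\la D\ra^{1/2}(\chi\zeta^\sharp).
\end{aligned}
\end{equation}
Set $\cH_Uu_1=u(1)$. By Proposition \ref{prop:energy} and the conservation of the mean, $\cH_U$ is bounded from $X^r$ to $X_0^r$. By \eqref{eq:sympl},
\[
\varsigma(\cT u,\cT u^\sharp)|_{\tau=1}=\int_0^1\theta|\chi\zeta^\sharp|_{1/4}^2\di\tau .
\]
Thus $\cH_Uu_1=0$ if and only if $\zeta^\sharp$ vanishes on $\omega:=\{\chi\ne0\}$ at all times. We call such solutions of the linearized system \emph{invisible}. The constants $(0,c)$ are invisible.

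We now show that $\cH_U$ is elliptic; compare \cite{DL} for the wave equation. Put $r_1=\sigma+s$.

\begin{proposition}\label{prop:Fred}
If $\alpha_0$ is small enough, depending on $r_1$, then for $0\le r\le r_1$ the operator $\cH_U:X^r\to X^r$ is Fredholm of index zero, and
\begin{equation}\label{eq:Fred}
\|u_1\|_r\le C_\alpha\big(\|\cH_Uu_1\|_r+[U]_{r+\mu}\|u_1\|_{-2}\big).
\end{equation}
\end{proposition}

\begin{proof}
By density we may take $u_1$ smooth in the estimates. Put
\[
n=\|u_1\|_r,\qquad n_-=\|u_1\|_{r-1/4}+[U]_{r+\mu}\|u_1\|_{-2},\qquad\Lambda=T_{\ell^{r+1/4}},
\]
and let $Y=\Lambda\cT u$ and $Y^\sharp=(v^\sharp,w^\sharp)=\Lambda\cT u^\sharp$. Proposition \ref{prop:energy} and Lemma \ref{lem:comm}, at the levels $r$ and $r-\frac14$, give
\begin{align*}
\|Y\|_{L^\infty X^{-1/4}}+\|Y^\sharp\|_{L^\infty X^{-1/4}}&\lesssim n+n_-,\\
\|\cL Y-(0,\theta\Lambda(\chi p))\|_{L^1X^{-1/4}}+\|\cL Y^\sharp\|_{L^1X^{-1/4}}&\lesssim\alpha_0n+n_-,\\
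\|Y^\sharp\|_{L^\infty X^{-1/2}}+\|\cL Y^\sharp\|_{L^1X^{-1/2}}&\lesssim n_- .
\end{align*}
The ellipticity of $\Lambda$, and \eqref{eq:energy} with data at time $\tau$, give $n\lesssim\|Y^\sharp(\tau)\|_{-1/4}+n_-$ for every $\tau$. Hence, by Proposition \ref{prop:obs},
\[
\int_0^1\theta|\chi\rho v^\sharp|_{1/4}^2\di\tau\ge cn^2-C_\alpha n_-^2 .
\]
Commuting $\Lambda$ with $\chi\la D\ra^{1/2}\chi$ and with $\rho$ gains one derivative, so
\[
\big|\Lambda(\chi p)-\chi\la D\ra^{1/2}(\chi\rho v^\sharp)\big|_{-1/4}\lesssim n_- .
\]
Now \eqref{eq:sympl} yields
\begin{equation}\label{eq:coerc}
\begin{aligned}
\varsigma(Y,Y^\sharp)|_{\tau=1}&\ge\int_0^1\theta|\chi\rho v^\sharp|_{1/4}^2\di\tau-C(\alpha_0n+n_-)(n+n_-)\\
&\ge\tfrac c2n^2-C_\alpha n_-^2,
\end{aligned}
\end{equation}
provided that $\alpha_0$ is small. The left side is at most $C(\|\cH_Uu_1\|_r+n_-)(n+n_-)$. Interpolating $X^{r-1/4}$ between $X^r$ and $X^{-2}$ gives \eqref{eq:Fred}.

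At $\tau=1$, the form $\varsigma$ defines an isomorphism $\mathcal{J}$ from $X^{-1/4}$ onto its dual, and $A=\Lambda\cT:X^r\to X^{-1/4}$ is Fredholm. By \eqref{eq:coerc}, $A^*\mathcal{J}A\cH_U$ is the sum of a coercive and a compact operator, so it is Fredholm of index zero. The same is true of $A^*\mathcal{J}A$, and hence of $\cH_U$.
\end{proof}

\subsection{Choice of the reference trajectory}
We fix $\alpha_0$ as in Proposition \ref{prop:Fred}. Consider a solution $U_*$ of \eqref{eq:WW} on $[0,T_*]$, smooth in $x$, whose pressure $P_*$ is piecewise constant in time with values in $C_c^\infty(\Omega)$. We call it \emph{regular} if it has the following two properties. As a function of $\tau=t/T_*$, it satisfies \eqref{eq:near} strictly, with $\alpha=T_*$. Its only invisible solutions in $X^{r_1}$ are the constants $(0,c)$.

\begin{lemma}\label{lem:regular}
There are regular solutions with $T_*$ arbitrarily small.
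\end{lemma}

\begin{proof}
Consider all piecewise constant pressures $P$ with values in $C_c^\infty(\omega)$ and $|P(t)|_\sigma\le1$. Apply Proposition \ref{prop:stab} with $\bar U=(\eta_*,0)$, $\eps=1$ and $\alpha=t$, so that $\mathrm{err}=O(t)$. If $T_0$ is small, the solution issued from $(\eta_*,0)$ exists on $[0,T_0]$ and is smooth in $x$, for every such $P$. Moreover, its restriction to any $[0,t]$, $0<t\le T_0$, satisfies \eqref{eq:near} strictly after rescaling.

Let $\mathcal{N}(P,t)\subset X^{r_1}$ be the space of initial values of the linearized solutions that are invisible on $[0,t]$. It is finite-dimensional by Proposition \ref{prop:Fred}, and it decreases with $t$. Choose a pair $(P,t_1)$, $0<t_1<T_0$, for which its dimension is minimal. Then a solution $u=(\zeta,\phi)$ that is invisible on $[0,t_1]$ remains invisible up to $T_0$, \emph{however the pressure is continued after $t_1$}.

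Continue the pressure by a fixed $p\in C_c^\infty(\omega)$ with $|p|_\sigma\le1$. Write $\mathcal{G}(U)=G(\eta)\psi$, so that $\zeta_t=\mathcal{G}'(U)u$. The right derivative at $t_1$,
\[
\zeta_{tt}=\mathcal{G}''(U)[\cF(U)+(0,p),u]+\mathcal{G}'(U)\cF'(U)u,
\]
vanishes on $\omega$. The values $U(t_1)$ and $u(t_1)$ do not depend on $p$. Subtracting the identity for $p=0$, we get $\mathrm{d}G(\eta)[\zeta]p=0$ on $\omega$ at time $t_1$. Since $\zeta=0$ on $\omega$ and $\supp p\subset\omega$, formula \eqref{eq:shape} shows that
\[
v=\rho^{-2}\zeta\,G(\eta)p\qquad\text{satisfies}\qquad v=G(\eta)v=0\quad\text{on }\omega .
\]
By Lemma \ref{lem:Runge}, $v=0$. By linearity, $\zeta\,(G(\eta)p+f)=0$ for all $p,f\in C_c^\infty(\omega)$. The density statement of the same lemma now gives $\zeta(t_1)=0$.

Continue $P$ by zero. Every pair $(P,t)$ with $t_1<t<T_0$ is also minimal, so $\zeta(t)=0$ for all these $t$. Then $G(\eta)\phi=\zeta_t=0$, so $u(t)=(0,c)$. By uniqueness for the linearized system, $u\equiv(0,c)$. We take $T_*=t_1$ and $P_*=P$.
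\end{proof}

\subsection{The nonlinear problem near a regular solution}

\begin{proposition}\label{prop:local}
Let $U_*$ be a regular solution. There is $\delta>0$ such that, if $U',U''\in\cX^s$ and
\[
\|U'-U_*(0)\|_\sigma+\|U''-U_*(T_*)\|_\sigma<\delta,
\]
then some control steers $U'$ to $U''$ in time $T_*$.
\end{proposition}

\begin{proof}
We use the time $\tau$, with $\alpha=T_*$ fixed. On $X^{r_1}$, the operator $\cH_{U_*}$ has index zero and a one-dimensional kernel. So its range is the hyperplane $X_0^{r_1}$. Its range on $X^0$ is closed, hence equal to $X_0^0$. Consequently its kernel on $X^0$ is also $\R(0,1)$.

We claim that, for $U$ close to $U_*$ in $E_{\mu+2}$,
\begin{equation}\label{eq:unif}
\|u_1\|_0\le C\|\cH_Uu_1\|_0\qquad\text{for all }u_1\in H^{1/2}\times H_0^0 .
\end{equation}
Here and below, constants may depend on $U_*$. We use the compactness argument of \cite{BLR}. If the claim fails, there are $U_n\to U_*$ and $u_{1,n}\in H^{1/2}\times H^0_0$ with $\|u_{1,n}\|_0=1$ and $\cH_{U_n}u_{1,n}\to0$. By \eqref{eq:Fred} with $r=0$, a subsequence has a weak limit $u_1\ne0$. The corresponding solutions of \eqref{eq:HUM} are bounded in $L^\infty X^0\cap W^{1,\infty}X^{-2}$. Testing against smooth functions and using the symmetry of $G$, we can pass to the limit in \eqref{eq:HUM}. We get $\cH_{U_*}u_1=0$, a contradiction.

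For these $U$ and $0\le r\le r_1$, the kernel of $\cH_U$ on $X^r$ is thus $\R(0,1)$, and its range is $X_0^r$. By \eqref{eq:Fred} and \eqref{eq:unif}, its inverse with values in $H^{r+1/2}\times H^r_0$ satisfies
\begin{equation}\label{eq:invH}
\|\cH_U^{-1}z\|_r\lesssim\|z\|_r+[U]_{r+\mu}\|z\|_0,\qquad z\in X_0^r .
\end{equation}

We apply Theorem \ref{thm:NM} to
\[
\Phi(u,p)=\big(\partial_\tau u-\alpha\cF(U_*+u)+\alpha\cF(U_*)-(0,\theta\chi p),\ u(0),\ u(1)\big),
\]
defined on the scale $E_a\times C([0,1];H^a)$, with $F_a=L^2(0,1;X_0^a)\times X_0^a\times X_0^a$. The bound on $\Phi''$ is \eqref{eq:tameF}. To invert $\Phi'$ on $(f,z_0,z_1)$, let $\tilde u$ solve the linearized system with source $f$ and initial value $z_0$. Then add to $(\tilde u,0)$ the pair $(u,p)$ of \eqref{eq:HUM} with $u_1=\cH_U^{-1}(z_1-\tilde u(1))$. By \eqref{eq:energy}, \eqref{eq:tameF1} and \eqref{eq:invH}, this right inverse satisfies \eqref{eq:NMinv}.

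Let $\tilde P$ be a smooth control close to $P_*$ in $L^2H^\sigma$. If $\delta$ is small, the theorem gives $(u,p)\in E_s\times C([0,1];H^s)$, small in the norm of index $\sigma$, with
\[
\Phi(u,p)=\big((0,\alpha(\tilde P-P_*)),\ U'-U_*|_{\tau=0},\ U''-U_*|_{\tau=1}\big).
\]
Then $U_*+u$ stays in $\cX^s$ and joins $U'$ to $U''$, with the control $P=\tilde P+\alpha^{-1}\theta\chi p$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:small}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\iota(\eta,\psi)=(\eta,-\psi)$. If $U$ solves \eqref{eq:WW} with pressure $P$, then $\iota U(-t)$ solves it with pressure $P(-t)$.

By Lemma \ref{lem:regular}, there is a regular solution $U_*$ with $T_*\le T/6$. Let $\delta$ be given by Proposition \ref{prop:local}, and let $U_1,U_2\in\cX^s$. By Proposition \ref{prop:approx}, in time at most $T/6$ we can steer $U_1$ to a state $U'\in\cX^s$ with $\|U'-U_*(0)\|_\sigma<\delta/2$. Likewise we can steer $\iota U_2$ to a state $\iota U''$ with $\|U''-U_*(T_*)\|_\sigma<\delta/2$. Reversing time, we steer $U''$ to $U_2$. Proposition \ref{prop:local} joins $U'$ to $U''$. Thus any state can be steered exactly to any other in time at most $T/2$.

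Now steer $U_0$ to $0$, and $0$ to $U_f$, and stay at rest in between so that the total time is $T$. Uniqueness of the solution follows from Proposition \ref{prop:stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
By hypothesis we may take $\eta_*=0$ in Sec.~\ref{sec:obs}. We check that $U_*=0$, with $P_*=0$, is regular for small $T_*$. An invisible solution satisfies
\[
\zeta_t=G(0)\phi,\qquad\phi_t=(\kappa\Delta-g)\zeta,\qquad\zeta=0\ \text{ on }\omega .
\]
So $\phi_t=0$ and $G(0)\phi_t=\zeta_{tt}=0$ on $\omega$. Lemma \ref{lem:Runge} gives $\phi_t=0$ on $\T^d$. Hence $\zeta=0$, and $\phi$ is constant. This argument does not involve the multiplicities of the eigenvalues, which is why no genericity is needed.

Take $T_*\le T/2$, and $\tilde P=0$ in the proof of Proposition \ref{prop:local}. We steer $U_0$ to $0$, wait, and steer $0$ to $U_f$. The last estimate of Theorem \ref{thm:NM} gives the bound.
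\end{proof}

\appendix

\section{Paradifferential calculus}\label{app:para}

Let $a(x,\xi)$ be homogeneous of degree $m$ and smooth in $\xi\ne0$. We set
\[
\widehat{T_au}(\xi)=\sum_{\xi'\ne0}\chi_B(\xi-\xi',\xi')\,\hat a(\xi-\xi',\xi')\,\hat u(\xi').
\]
The smooth cutoff $\chi_B(\xi'',\xi')$ is even and homogeneous of degree zero. It equals $1$ for $|\xi''|\le|\xi'|/20$ and $0$ for $|\xi''|\ge|\xi'|/10$. The same formula without the cutoff defines $\mathrm{Op}(a)$. An operator has order $m$ if it maps $H^r$ to $H^{r-m}$ for all $r$. We write $\{a,a'\}=\partial_\xi a\cdot\partial_xa'-\partial_xa\cdot\partial_\xi a'$.

Let $a,a'$ have degrees $m,m'$. The following rules are standard; see \cite{Met} and \cite[Sec.~3.1]{ABZ}, and the appendices of \cite{ABH,Zhu} for the torus.
\begin{itemize}
\item $T_a$ has order $m$, and $T_a^*-T_{\bar a}$ has order $m-1$.
\item $T_aT_{a'}-T_{aa'}$ has order $m+m'-1$.
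\item $[T_a,T_{a'}]+\ii T_{\{a,a'\}}$ has order $m+m'-2$.
\end{itemize}
For each $r$, the operator norms are controlled by the $C^2_x$ norms of finitely many $\xi$-derivatives of the symbols on $|\xi|=1$. If $a\ge c|\xi|^m$, these rules applied to $1/a$ and $\sqrt a$ show that $T_a:H^r\to H^{r-m}$ is Fredholm, and give the elliptic estimate and G\aa rding's inequality:
\[
|u|_r\lesssim|T_au|_{r-m}+|u|_{r-2},\qquad\operatorname{Re}\la T_au,u\ra\ge c'|u|_{m/2}^2-C|u|_{(m-1)/2}^2 .
\]
Finally, $\mathrm{Op}(a)-T_a$ involves only frequencies with $|\xi'|\lesssim|\xi-\xi'|$. So for $m\le2$ and $r\ge-2$,
\begin{equation}\label{eq:OpT}
|(\mathrm{Op}(a)-T_a)u|_{r+1}\lesssim\sup_{|\xi|=1}|a(\cdot,\xi)|_{r+d+8}\,|u|_{-2}.
\end{equation}
The same bound holds for $au-T_au$ when $a=a(x)$.

\section{A Nash--Moser--H\"ormander theorem}\label{app:NM}

Let $(\mathsf{E}_a)_{a\ge0}$ be the scale $E_a$ or the scale $E_a\times C([0,1];H^a)$. Let $(F_a)_{a\ge0}$ be a finite product of the spaces $L^2(0,1;X_0^a)$ and $X_0^a$. On these scales the truncations $S_j$ satisfy the smoothing axioms of \cite[Sec.~2]{BH}. The square of each norm is bounded by a constant times the sum of the squared norms of the dyadic blocks. In the Hilbert spaces $F_a$ the blocks are orthogonal, so the summability condition imposed on the data in \cite{BH} always holds. The following is therefore \cite[Theorem 2.1]{BH}, with the parameters there chosen as $a_0=\mu$, $a_1=\mu+2$, $\alpha=\beta=\sigma$, $a_2=2\sigma$ and $c=s-\sigma$.

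\begin{theorem}[Baldi--Haus]\label{thm:NM}
Let $s\ge\sigma$, and let $\mathcal{V}$ be a ball centred at $0$ in $\mathsf{E}_\mu$. For $0\le a\le\sigma+s-\mu$, let $\Phi:\mathcal{V}\cap\mathsf{E}_{a+\mu}\to F_a$ be of class $C^2$, with $\Phi(0)=0$ and
\[
\|\Phi''(u)[v,w]\|_a\le M(a)\big(\|v\|_{a+\mu}\|w\|_\mu+\|v\|_\mu\|w\|_{a+\mu}+(1+\|u\|_{a+\mu})\|v\|_\mu\|w\|_\mu\big).
\]
Let $0<\delta_1\le1$. Suppose that, for $u\in\mathcal{V}\cap\bigcap_a\mathsf{E}_a$ with $\|u\|_{\mu+2}\le\delta_1$, the operator $\Phi'(u)$ has a right inverse $\Psi(u):\bigcap_aF_a\to\mathsf{E}_{\sigma+s}$ with
\begin{equation}\label{eq:NMinv}
\|\Psi(u)f\|_a\le L(a)\big(\|f\|_a+(1+\|u\|_{a+\sigma})\|f\|_0\big),\qquad\mu+2\le a\le\sigma+s .
\end{equation}
Here $L$ and $M$ are positive increasing functions. Put $\mathsf{L}=L(2\sigma)$ and $\mathsf{M}=M(2\sigma-\mu)$. There is $C=C(\mu)$ such that, for every $f\in F_s$ with
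\[
C\,\mathsf{L}\max(\delta_1^{-1},\mathsf{L}\mathsf{M})\,\|f\|_\sigma\le1,
\]
the equation $\Phi(u)=f$ has a solution $u\in\mathsf{E}_s$ with $\|u\|_\sigma\le C\mathsf{L}\|f\|_\sigma$. Moreover $\|u\|_s\le C'\|f\|_s$, with $C'$ independent of $f$.
\end{theorem}

\end{document}
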